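\documentclass[a4paper,12pt]{amsart}
\usepackage{fullpage,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\CP}{\mathbb P}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\Speh}{\operatorname{Speh}}

\begin{document}

\title{On the extremal cases of the construction problem for weight $k$ Hodge numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Schreieder realized any symmetric collection $(h^{p,q})_{p+q=k}$ by a smooth complex projective variety of dimension $\geq k+1$, assuming a quadratic lower bound on $h^{m,m}$ if $k=2m$.
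We improve this in two directions.
In every even weight we reach the optimal bound $h^{m,m}\geq 1$, provided that the remaining numbers are sufficiently divisible and lie in an explicit cone with nonempty interior.
In every odd weight we reach the optimal dimension $k$ without any assumption.
This solves the construction problem for a single odd weight in all dimensions.
\end{abstract}

\maketitle

\section{Introduction}
The $k$-th cohomology group of a smooth complex projective variety $X$ has a Hodge decomposition
\[
H^k(X,\C)=\bigoplus_{p+q=k}H^{p,q}(X)\ ,
\]
and the dimensions $h^{p,q}(X)$ of the summands are symmetric in $p$ and $q$.
Simpson \cite{Si} asked which symmetric collections $(h^{p,q})_{p+q=k}$ of natural numbers arise in this way.
Schreieder \cite[Theorem 1]{Sch} proved that all of them do, in each dimension $\geq k+1$, as long as for $k=2m$ one has
\begin{equation}\label{eq:quadratic}
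h^{m,m}\geq m\cdot\lfloor (m+3)/2\rfloor+\lfloor m/2\rfloor^2\ .
\end{equation}
Arapura \cite{Ar} realized all symmetric collections by sub-Hodge structures of some $H^k(X)$, and Paulsen--Schreieder \cite{PS} realized all Hodge diamonds modulo any given integer.
Neither of these two results prescribes the actual Hodge numbers of $H^k(X)$.

Schreieder's theorem has two restrictions, one on the middle Hodge number and one on the dimension.
We treat them in turn.

\subsection{The smallest middle Hodge number}
The powers of an ample class force $h^{m,m}\geq 1$.
This bound is sufficient for $m=1$ by \cite[Theorem 15]{Sch}, and the optimal bound for $m\geq 2$ is left open there.
Our first result reaches $h^{m,m}=1$ in all even weights.

\begin{theorem}\label{thm:one}
For each even $k=2m\geq 2$ there is an integer $N\geq 1$ with the following property.
Let $(h^{p,q})_{p+q=k}$ be a symmetric collection of natural numbers with
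\[
h^{m,m}\geq 1\ .
\]
Assume that $N$ divides $h^{p,q}$ for all $p\neq q$, and that
\begin{equation}\label{eq:cone}
h^{m+1,m-1}+\cdots+h^{m+s,m-s}\ \leq\ h^{k,0}+\cdots+h^{k-s+1,s-1}\quad\text{for all }1\leq s\leq m/2\ .
\end{equation}
Then these are the weight $k$ Hodge numbers of a smooth complex projective variety of dimension $k+1$.
\end{theorem}

Condition (\ref{eq:cone}) holds if $h^{k,0}\geq h^{k-1,1}\geq\cdots\geq h^{m+1,m-1}$.
It also holds for arbitrary inner Hodge numbers once $h^{k,0}$ is large.
In particular,
\[
(Ng,0,\ldots,0,1,0,\ldots,0,Ng)
\]
is realized for every $g\geq 0$.
The cone (\ref{eq:cone}) has nonempty interior, so the condition $h^{m,m}=1$ imposes no polynomial relation on $h^{k,0},\ldots,h^{m+1,m-1}$.
For $h^{m,m}=1$, our examples have the rational cohomology of projective space in all degrees $<k$.

\subsection{The smallest dimension}
A nonzero $h^{k,0}$ requires dimension at least $k$.
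In dimension exactly $k$, the Lefschetz hyperplane theorem no longer controls $H^k$.
Two special cases are treated in \cite{Sch}: collections of even numbers with $h^{k,0}=0$ (Corollary 13), and collections with only one nonzero pair of entries with $p\neq q$, of size $(3^c-1)/2$ (Theorem 17).
In odd weight we remove all such assumptions.

\begin{theorem}\label{thm:odd}
Let $k$ be odd.
Every symmetric collection $(h^{p,q})_{p+q=k}$ of natural numbers is realized by a smooth complex projective variety $X$ of dimension $k$.
Moreover, $X$ can be chosen with $h^{p,q}(X)=0$ whenever $p\neq q$ and $p+q\neq k$.
\end{theorem}

\begin{corollary}\label{cor:odd}
Let $k$ be odd and $n\geq 1$.
A symmetric collection $(h^{p,q})_{p+q=k}$ of natural numbers is realized by a smooth complex projective $n$-fold if and only if $h^{p,q}=0$ for all $p>n$.
\end{corollary}

In even weight the same construction gives the following.

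\begin{theorem}\label{thm:even}
Let $k=2m\geq 2$.
There are constants $c(k)$ and $C(k,g)$, $g\geq 0$, such that a symmetric collection $(h^{p,q})_{p+q=k}$ of natural numbers is realized by a smooth complex projective $k$-fold in each of the following cases:
\begin{enumerate}
\item $h^{m,m}\geq C(k,h^{k,0})+c(k)\cdot\sum_{0<q<m}h^{k-q,q}$;
\item $h^{k,0}=0$ and $h^{m,m}\geq C(k,0)$.
\end{enumerate}
\end{theorem}

For $k=2$ the dependence on $h^{k,0}$ cannot be avoided, since surfaces satisfy $h^{1,1}>h^{2,0}$ by \cite[Proposition 22]{Sch}.

\subsection{What remains open}
In odd weight the answer is now complete, but in even weight it is not.
We do not know whether Theorem \ref{thm:one} holds with $N=1$ and without (\ref{eq:cone}), and we do not compute $N$.
For even $k\geq 4$, we also do not know whether the bound in Theorem \ref{thm:even} can be chosen to depend on $k$ alone.

\subsection{Organization of the paper}
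Section \ref{sec:outline} is an outline.
Section \ref{sec:operations} contains two operations on primitive cohomology, and Section \ref{sec:ball} provides the varieties to which we apply them.
Theorem \ref{thm:one} is proved in Section \ref{sec:proofone}.
Sections \ref{sec:divisors} and \ref{sec:proofodd} are independent of the rest and prove the results in dimension $k$.

\subsection{Notation and conventions}
Zero is a natural number, and cohomology has complex coefficients unless stated otherwise.
A polarized variety is a connected smooth complex projective variety $Y$ with an ample line bundle $L$.
A group action on it includes a lift to $L$.
We put
\[
P^j(Y):=H^j(Y)/\bigl(c_1(L)\wedge H^{j-2}(Y)\bigr)\ .
\]
For $j\leq\dim Y$ this is isomorphic to the primitive cohomology.
We write $\mu$ for the group of third roots of unity and $\chi:\mu\to\C^\ast$ for the inclusion.

\section{Outline of the constructions}\label{sec:outline}
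The bound (\ref{eq:quadratic}) comes from the $(p,p)$-classes created by products and blow-ups, and neither operation is available if $h^{1,1}=1$.
We take products of affine cones instead.
This identifies all the polarizations, and in low degrees it multiplies the primitive cohomology.
Combining it with a group action on a power of an elliptic curve, we can move primitive classes from degree $d$ to degree $d+1$ without creating other classes below the middle degree.
This works as long as $d$ is at least half the dimension.

To start the process, we need a variety of dimension $2d-1$ whose first primitive class of positive degree has degree $d$.
We find it among the ball quotients studied by Kottwitz \cite{Ko} and Clozel \cite{Cl}.
We do not control the number of these classes, which accounts for $N$.
We also cannot separate their two Hodge types, which accounts for (\ref{eq:cone}).

In dimension $k$ we use smooth models of Schreieder's abelian quotients of products of hyperelliptic curves.
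We construct such models for every genus, and we construct them as divisors in a blow-up of projective space with only $(p,p)$-classes.
They can therefore be used as blow-up centers of codimension two in a modification of any variety.

\section{Two operations on primitive cohomology}\label{sec:operations}

\subsection{Products of cones}
The following is a variant of the Godeaux--Serre construction, cf.\ \cite[Lemma 6]{Sch}.
The way in which the action is made free is close to the covering construction of Kresch--Vistoli \cite{KV}.

\begin{lemma}\label{lem:cones}
Let $Y_1,\ldots,Y_t$ be polarized varieties of dimension $\geq n\geq 1$.
Let a finite group $G$ act on their disjoint union, possibly permuting the components.
Then there is a polarized $n$-fold $Z$ with a free $G$-action such that, in degrees $<n$, there is a $G$-equivariant isomorphism
\[
P^\ast(Z)\cong P^\ast(Y_1)\otimes\cdots\otimes P^\ast(Y_t)
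\]
which preserves Hodge types.
\end{lemma}

\begin{proof}
After passing to a common power, we may assume that all polarizations $L_i$ are very ample.
Let $\hat Y_i\subseteq H^0(Y_i,L_i)^\vee$ be the affine cone and $Y_i^\times:=\hat Y_i\setminus\{0\}$.
Let $R$ be the sum of $n+1$ copies of the regular representation of $G$.
Then $G$ acts on the projective variety $\overline W$ and on its smooth open subset $W$, where
\[
\overline W:=\CP\Bigl(\prod\nolimits_i\hat Y_i\times R\Bigr)\ ,\qquad W:=\Bigl(\prod\nolimits_i Y_i^\times\times R\Bigr)/\C^\ast\ .
\]
Since $\dim\hat Y_i>n$, the complement of $W$ has codimension $>n$.
If a point of $W$ is fixed by $g\neq 1$, then its $R$-coordinate lies in an eigenspace of $g$.
Hence the fixed locus of $g$ has codimension $>n$ as well.

A projective embedding of $\overline W/G$ gives a finite morphism $\overline W\to\CP^M$.
Let $Z$ be the preimage of a general linear subspace of codimension $\dim W-n$.
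It misses the loci just described.
So $Z\subseteq W$, the action on $Z$ is free, and $Z$ is smooth by Bertini's theorem.
By the Lefschetz theorem for quasi-finite morphisms from smooth varieties \cite[Part II, Section 1.2]{GM}, the restriction $H^j(W)\to H^j(Z)$ is an isomorphism for $j<n$.
We polarize $Z$ by $\mathcal O(1)$.

By Hard Lefschetz on $Z$, cup product with $c_1(\mathcal O(1))$ is injective on $H^{j-1}(W)$ for $j<n$.
The Gysin sequence of the $\C^\ast$-bundle $\prod Y_i^\times\times R\to W$ therefore gives
\[
P^j(Z)\cong H^j\Bigl(\prod\nolimits_i Y_i^\times\Bigr)\quad\text{for }j<n\ .
\]
In the same way, $H^j(Y_i^\times)\cong P^j(Y_i)$ for $j<n$.
All maps are equivariant morphisms of mixed Hodge structures, so the K\"unneth formula proves the lemma.
\end{proof}

\subsection{Raising the degree}

\begin{definition}
Let $0<d<n$.
A polarized $n$-fold $Y$ with an action of $\mu$ is called $d$-pure if $P^d(Y)^\mu=0$ and if $P^j(Y)=0$ for all $0<j<n$ with $j\neq d$.
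In this case
\[
P^d(Y)=V(Y)\oplus\overline{V(Y)}\ ,
\]
where $V(Y)$ denotes the $\chi$-eigenspace.
\end{definition}

On the level of Hodge structures, the next operation is a half twist in the sense of van Geemen \cite{vG}.
The point is that it can be carried out without creating any other class below the middle degree.

\begin{proposition}\label{prop:twist}
Let $Y$ be a $d$-pure $n$-fold with $d+1<n\leq 2d$, and let $\delta$ be $(1,0)$ or $(0,1)$.
Then there is a $(d+1)$-pure $n$-fold $Y'$ such that $V(Y')$ is isomorphic to $V(Y)$, with all Hodge types shifted by $\delta$.
\end{proposition}

\begin{proof}
Let $E$ be the elliptic curve with an action of $\mu$ such that $E/\mu=\CP^1$.
Then $H^1(E)=H_\chi\oplus H_{\overline\chi}$ is a sum of two eigenlines.
After inverting the action if necessary, $H_{\overline\chi}$ has type $\delta$.

The group $G_0:=\mu^n\rtimes\Sym(n)$ acts on $A:=E^n$ with quotient $\Sym^n\CP^1=\CP^n$.
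We polarize $A$ by the pullback of $\mathcal O(1)$.
Let $Y_1,\ldots,Y_n$ be copies of $Y$.
Then $G_0$ acts on their disjoint union: $\Sym(n)$ permutes the copies, and the $i$-th factor of $\mu^n$ acts on $Y_i$.
We let one further copy of $\mu$ act on all $Y_i$ simultaneously and trivially on $A$.
Apply Lemma \ref{lem:cones} to $Y_1,\ldots,Y_n,A$ and $G:=G_0\times\mu$, and put
\[
Y':=Z/G_0\ .
\]
This is a polarized $n$-fold with an action of $\mu$.

Since $2d\geq n$, products of classes of positive degree from two different $Y_i$ do not occur in degrees $<n$.
In these degrees we thus have
\begin{equation}\label{eq:twist}
P^\ast(Y')\cong P^\ast(A)^{G_0}\oplus\Bigl(\bigoplus_{i=1}^nP^d(Y_i)\otimes P^\ast(A)\Bigr)^{G_0}\ .
\end{equation}
The first summand is $P^\ast(\CP^n)=\C$, in degree zero.
The stabilizer of the index $1$ in $G_0$ is $\mu\times G_1$, where $G_1=\mu^{n-1}\rtimes\Sym(n-1)$ acts trivially on $Y_1$.
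So the second summand is isomorphic to
\[
\bigl(P^d(Y)\otimes P^\ast(A)^{G_1}\bigr)^\mu\ .
\]
Now $A/G_1=E\times\CP^{n-1}$.
Its polarization has class $\omega+h$, where $\omega\in H^2(E)$ and $h$ is the hyperplane class.
As $n\geq 2$ and $\omega^2=0$, we get
\[
P^\ast(A)^{G_1}=H^\ast(E)[h]/(h^n,\omega+h)\cong H^\ast(E)\ .
\]
Since $P^d(Y)^\mu=0$, the groups $H^0(E)$ and $H^2(E)$ contribute nothing.
Hence the second summand of (\ref{eq:twist}) is
\[
\bigl(V(Y)\otimes H_{\overline\chi}\bigr)\oplus\bigl(\overline{V(Y)}\otimes H_\chi\bigr)\ ,
\]
which lies in degree $d+1$.
The additional copy of $\mu$ acts on these two spaces by $\chi$ and $\overline\chi$ respectively.
\end{proof}

\section{Ball quotients}\label{sec:ball}
This section proves the following.

\begin{proposition}\label{prop:ball}
For each $d\geq 2$ there is a $d$-pure variety $Y$ of dimension $2d-1$ such that $P^d(Y)$ is nonzero and has only the Hodge types $(d,0)$ and $(0,d)$.
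\end{proposition}

Clozel \cite{Cl} showed that the cohomology of Kottwitz's ball quotients outside the middle degree is governed by the residual spectrum of a general linear group.
Proposition \ref{prop:ball} is an application of his method, in the form given in \cite{HT}.
We only have to choose a level structure which singles out one degree and provides the action of $\mu$.

\subsection{Results on simple Shimura varieties}
Put $r:=2d$, $K:=\Q(\sqrt{-7})$, $F^+:=\Q(\sqrt{17})$ and $F:=KF^+$, with complex conjugation $c$.
The prime $2$ splits completely in $F$, and we fix a place $v$ above it.
Let $B$ be the central division algebra of degree $r$ over $F$ with invariants $1/r$ at $v$, $-1/r$ at $v^c$, and $0$ elsewhere.
It is ramified above exactly one place of $F^+$, and $1+[F^+:\Q]\cdot r/2$ is odd.
So $B$ satisfies the assumptions of \cite[Section I.7]{HT}, see also \cite[Section 2]{TY}.

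We obtain a unitary similitude group $\mathbf G$ over $\Q$, with signatures $(1,r-1)$ and $(0,r)$, such that
\[
\mathbf G(\Q_2)=\Q_2^\times\times D^\times\times\GL_r(\Q_2)\ ,\qquad D:=B_v^{\mathrm{op}}\ .
\]
Each sufficiently small compact open subgroup $U\subseteq\mathbf G(\A_f)$ defines a smooth projective scheme $X_U$ over $F$.
The components of $X_U(\C)$ are ball quotients of dimension $r-1$, and we polarize them by their canonical bundles.
Fix a prime $l$ and an isomorphism $\overline\Q_l\cong\C$.
Then
\[
H^j(X_U)=\bigoplus_\pi\pi^U\otimes R^j(\pi)\ ,
\]
where $\pi$ runs through the irreducible admissible representations of $\mathbf G(\A_f)$ and $R^j(\pi)$ is an $l$-adic representation of $\operatorname{Gal}(\overline F/F)$.
The canonical class is $\mathbf G(\A_f)$-invariant, so each $R^\ast(\pi)$ satisfies Hard Lefschetz.
We write $\pi_v$ for the component of $\pi$ on $D^\times$.

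By M\oe glin--Waldspurger \cite{MW}, each discrete automorphic representation of $\GL_r(\A_F)$ is of the form $\Speh_b(\sigma)$, for a unique $b\mid r$ and a unique cuspidal representation $\sigma$ of $\GL_{r/b}(\A_F)$.
Here $\Speh_b(\sigma)$ is the irreducible quotient of the representation induced from
\[
\sigma|\det|^{(b-1)/2}\otimes\sigma|\det|^{(b-3)/2}\otimes\cdots\otimes\sigma|\det|^{(1-b)/2}\ .
\]
For a supercuspidal representation $\rho$ of $\GL_{r/s}(\Q_2)$ we define $\Speh_s(\rho)$ in the same way, and $\St_s(\rho)$ denotes the discrete series representation with the same cuspidal support.
We use the following known results.

\begin{enumerate}
\item[(A)] \emph{Base change} \cite[Theorems VI.1.1, VI.2.1 and Corollary VI.2.7]{HT}.
If $R^\ast(\pi)\neq 0$, then $\pi$ has a base change $\Pi$.
This is a discrete automorphic representation of $\GL_r(\A_F)$ with $\Pi^\vee\cong\Pi^c$ and with the infinitesimal character of the trivial representation.
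If $\pi_v$ corresponds to $\St_s(\rho)$ under the Jacquet--Langlands correspondence, then $\Pi_v$ is $\St_s(\rho)$ or $\Speh_s(\rho)$.
If $\Pi$ is cuspidal, then $R^j(\pi)=0$ for $j\neq r-1$.

\item[(B)] \emph{Descent} \cite[Theorems VI.1.1 and VI.2.9]{HT}, \cite{Cl}.
Let $\Pi$ be a discrete automorphic representation of $\GL_r(\A_F)$ with trivial central character and $\Pi^\vee\cong\Pi^c$.
Assume that $\Pi_\infty$ is cohomological for trivial coefficients and that $\Pi_v=\Speh_s(\rho)$ with $\rho$ supercuspidal.
Then $\Pi$ is the base change of some $\pi$ with $R^\ast(\pi)\neq 0$.

\item[(C)] \emph{Frobenius eigenvalues} \cite[Theorem 1]{Ko}, see also \cite[Theorem 1.1]{SS}.
In the situation of (A) there is an integer $\nu$ such that the following holds for almost all places $w$ of $F$ above completely split primes.
The virtual multiset of Frobenius eigenvalues at $w$ on $\sum_j(-1)^jR^j(\pi)$ consists of $\nu$ copies of the Satake parameters of $\Pi_w^\vee$, all multiplied by one nonzero scalar.

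\item[(D)] \emph{Rank two} \cite[Theorem VII.1.9 and Corollary VII.1.11]{HT}.
Let $\sigma'$ be a regular algebraic cuspidal representation of $\GL_2(\A_F)$ which is conjugate self-dual and square integrable at some finite place.
Then $\sigma'$ is tempered at all finite places.
It has a two-dimensional $l$-adic Galois representation whose Frobenius eigenvalues at almost every place are, up to a scalar, the Satake parameters of $\sigma'^\vee$.
This representation is de Rham.
For each embedding of $F$, its two Hodge--Tate weights differ by the same amount as the two entries of the infinitesimal character.

\item[(E)] \emph{Level zero} \cite{SZ,BH}.
An irreducible representation of $D^\times$ which is trivial on the principal units restricts on $\mathcal O_D^\times$ to one Frobenius orbit of characters of $\F_{2^r}^\times$.
Under the Jacquet--Langlands correspondence, those with an orbit of length $a$ correspond exactly to the representations $\St_{r/a}(\rho)$ with $\rho$ a level zero supercuspidal representation of $\GL_a(\Q_2)$.
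\end{enumerate}

\subsection{The level structure}
Since $r$ is even, the cubes have index three in $\F_{2^r}^\times$.
Let $U_v\subseteq\mathcal O_D^\times$ be their preimage.
This subgroup is normal in $D^\times$, and we fix an isomorphism $\mathcal O_D^\times/U_v\cong\mu$.
We only consider levels $U=U_v\times U^v$, so that $\mu$ acts on $X_U$.

A character $\theta$ of $\F_{2^r}^\times$ has a Frobenius orbit of length at most two if and only if $\theta^3=1$, and of length one if and only if $\theta=1$.
So $\pi_v$ has a nonzero $U_v$-fixed vector precisely if it is as in (E) with $a\in\{1,2\}$.
The group $\mu$ acts trivially on $\pi_v$ if $a=1$, and without nonzero invariants if $a=2$.

\begin{lemma}\label{lem:vanishing}
We have $P^j(X_U)=0$ for $0<j<r-1$ with $j\neq d$.
The group $\mu$ acts trivially on $H^0(X_U)$, and $P^d(X_U)^\mu=0$.
The only possible Hodge types in $P^d(X_U)$ are $(d,0)$ and $(0,d)$.
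\end{lemma}

\begin{proof}
Let $\pi$ contribute to $H^\ast(X_U)$, and let $\Pi=\Speh_b(\sigma)$ be its base change.
By uniqueness, $\sigma^\vee\cong\sigma^c$, and so $\sigma$ is unitary.
If $b=1$, then $\pi$ contributes only to degree $r-1$ by (A).
We therefore assume $b\geq 2$.

\textbf{The possible values of $b$.}
The representation $\pi_v$ corresponds to $\St_s(\rho)$, where $s=r/a$ and $a\in\{1,2\}$.
By (A), the cuspidal support of $\Pi_v$ is a segment of $s$ consecutive twists of $\rho$.
It is also the union of $b$ consecutive twists of the cuspidal support of $\sigma_v$.
So the latter consists of $s/b$ twists $\rho|\det|^x$, whose exponents $x$ form an arithmetic progression with difference $b\geq 2$.
No two of these twists are linked, and thus $\sigma_v$ is fully induced from them.
As $\sigma_v$ is unitary and generic, all exponents satisfy $|x|<1/2$, see \cite{Ta}.
Hence $s=b$, that is,
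\[
(a,b)=(1,r)\qquad\text{or}\qquad(a,b)=(2,d)\ ,
\]
and $\sigma$ is a representation of $\GL_a(\A_F)$ which is supercuspidal at $v$.

Suppose that $a=2$.
The infinitesimal character of $\Pi$ forces that of $\sigma$ to be $(d/2,-d/2)$ at each embedding.
If $d$ is odd, we put $\sigma':=\sigma$.
If $d$ is even, we let $\sigma'$ be the twist of $\sigma$ by a unitary Hecke character of $F$ which extends the quadratic character of $\A_{F^+}^\times$ attached to $F$.
In both cases (D) applies to $\sigma'$.
It gives a Galois representation $\varrho$ whose Hodge--Tate weights differ by $d$.

\textbf{The degrees.}
Let $w$ be as in (C), with residue field of order $q$.
The Satake parameters $\alpha_1,\ldots,\alpha_a$ of $\sigma_w^\vee$ have absolute value one.
This is clear for $a=1$ and follows from (D) for $a=2$.
The Satake parameters of $\Pi_w^\vee$ are
\[
\alpha_i\cdot q^{(1-b)/2},\ \alpha_i\cdot q^{(3-b)/2},\ \ldots,\ \alpha_i\cdot q^{(b-1)/2}\qquad(1\leq i\leq a)\ .
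\]
For almost all $w$, the Frobenius eigenvalues on $R^j(\pi)$ have absolute value $q^{j/2}$ by the Weil conjectures.
So there is no cancellation in (C).
It follows that $R^\ast(\pi)$ lives in $b$ degrees $j_0,j_0+2,\ldots,j_0+2b-2$ and has dimension $a|\nu|$ in each of them.
By Hard Lefschetz, $j_0=r-b$ and the primitive part of $R^\ast(\pi)$ is $R^{r-b}(\pi)$.
It lies in degree $0$ if $a=1$ and in degree $d$ if $a=2$.
Since $d<r-1$, this proves all assertions except the last one.

\textbf{The Hodge types.}
Let $a=2$ and $R:=R^d(\pi)$.
Up to a common scalar, the Frobenius eigenvalues at $w$ on $R$ are $\alpha_1$ and $\alpha_2$, each taken $|\nu|$ times.
The places $w$ in (C) have density one.
By Chebotarev's theorem, $R\otimes R^\vee$ and $(\varrho\otimes\varrho^\vee)^{\oplus\nu^2}$ thus have the same semisimplification.
For each embedding of $F$, the differences of the Hodge--Tate weights of $R$ are therefore $0$ and $\pm d$, and $d$ occurs.
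These weights lie in $[0,d]$, because $R$ occurs in $H^d(X_U)$.
So they are $0$ and $d$.
The Hodge--Tate decomposition \cite{Fa} now shows that $P^d(X_U)$ has only the types $(d,0)$ and $(0,d)$.
\end{proof}

\begin{lemma}\label{lem:nonvanishing}
If $U^v$ is small enough, then $P^d(X_U)\neq 0$.
\end{lemma}

\begin{proof}
Let $\epsilon$ be the quadratic character of $K$, which is odd and has conductor $7$.
For $7\mid M$, let $s(M)$ be the dimension of the space of cusp forms of weight $d+1$, level $M$ and character $\epsilon^{d+1}$.
For large primes $p$, the dimension formula \cite{CO} gives
\[
s(28p)-2s(14p)+s(7p)=\frac{d}{12}\cdot 8(p+1)+O(1)>0\ .
\]
Only newforms whose level is exactly divisible by $4$ contribute to the left-hand side.
Let $\sigma_0$ be the unitary cuspidal representation attached to such a newform, and let $\rho$ be its component at $2$.

The central character of $\rho$ is unramified, and $\Q_2^\times$ has no character of conductor exponent one.
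Hence no principal series or special representation with this central character has conductor exponent two.
So $\rho$ is supercuspidal of conductor exponent two, that is, of level zero.

Let $\sigma$ be the base change of $\sigma_0$ to $F$, see \cite{La}.
It is cuspidal because $\sigma_v=\rho$.
Its central character is trivial because $K\subseteq F$, and so $\sigma^\vee\cong\sigma\cong\sigma^c$.
At each infinite place, $\Pi:=\Speh_d(\sigma)$ is unitarily induced from the character
\[
(\det/|\det|)^{d}\otimes(\det/|\det|)^{-d}
\]
of $\GL_d(\C)\times\GL_d(\C)$, where $|\cdot|$ is the usual absolute value.
This is the cohomological representation with trivial coefficients attached to the partition $(d,d)$, see \cite{VZ}.
By (B), $\Pi$ is the base change of some $\pi$ with $R^\ast(\pi)\neq 0$.
By (A) and (E), $U_v$ acts trivially on $\pi_v$.
Thus $\pi^U\neq 0$ for small $U^v$, and the proof of Lemma \ref{lem:vanishing} shows that $\pi$ contributes to $P^d(X_U)$.
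\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ball}]
By Lemma \ref{lem:nonvanishing}, some component $Y$ of some $X_U(\C)$ has $P^d(Y)\neq 0$.
Since $\mu$ acts trivially on $H^0(X_U)$, it preserves $Y$.
The remaining properties follow from Lemma \ref{lem:vanishing}.
\end{proof}

\section{Proof of Theorem \ref{thm:one}}\label{sec:proofone}
Put $n:=k+1=2m+1$.
Let $\mathcal M\subseteq\Z^m$ be the set of vectors
\[
\bigl(h^{k,0}(X),h^{k-1,1}(X),\ldots,h^{m+1,m-1}(X)\bigr)\ ,
\]
where $X$ is a polarized $n$-fold such that $P^j(X)=0$ for $0<j<k$ and $P^k(X)$ has no part of type $(m,m)$.
Any such $X$ has $h^{m,m}(X)=1$.
Projective space shows $0\in\mathcal M$, and Lemma \ref{lem:cones} with trivial $G$ shows that $\mathcal M$ is closed under addition.
Let $e_0,\ldots,e_{m-1}$ be the standard basis of $\Z^m$, where $e_q$ corresponds to $h^{k-q,q}$.

Let $i,j\geq 0$ with $i+j\leq m-1$, and put $d:=k-i-j$.
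Then $d<n\leq 2d-1$.
We apply Lemma \ref{lem:cones}, with $t=1$ and $G=\mu$, to the variety from Proposition \ref{prop:ball}.
This gives a $d$-pure $n$-fold $Y$, which we choose once for each $d$.
The space $V(Y)$ has parts of types $(d,0)$ and $(0,d)$, say of dimensions $\alpha$ and $\beta$, and
\[
N_d:=\alpha+\beta>0\ .
\]
Now apply Proposition \ref{prop:twist} $i$ times with $\delta=(1,0)$ and $j$ times with $\delta=(0,1)$.
The result is a $k$-pure $n$-fold $X$ such that $V(X)$ has parts of types $(k-j,j)$ and $(i,k-i)$, of dimensions $\alpha$ and $\beta$.
Neither type is $(m,m)$, and so $\alpha e_j+\beta e_i\in\mathcal M$.
For $i=j$ this vector is $N_de_i$.
In general, we may interchange $i$ and $j$ and add the two vectors to obtain $N_d(e_i+e_j)$.
With $N:=\operatorname{lcm}(N_{m+1},\ldots,N_{2m})$, we conclude:
\begin{equation}\label{eq:generators}
N(e_i+e_j)\in\mathcal M\ \text{ if }i+j\leq m-1\ ,\qquad Ne_i\in\mathcal M\ \text{ if }2i\leq m-1\ .
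\end{equation}

Let $(h^{p,q})$ be as in the theorem.
Consider the multiset which contains each $q\in\{0,\ldots,m-1\}$ exactly $h^{k-q,q}/N$ times.
For $s=1,\ldots,\lfloor m/2\rfloor$ in this order, we pair each copy of $m-s$ with an element $\leq s-1$ which has not been used yet.
This is possible by (\ref{eq:cone}).
Each pair has sum at most $m-1$, and each unpaired element is at most $m-1-\lfloor m/2\rfloor\leq(m-1)/2$.
By (\ref{eq:generators}), the vector $(h^{k,0},\ldots,h^{m+1,m-1})$ therefore lies in $\mathcal M$.

This proves the theorem for $h^{m,m}=1$.
The general case follows by blowing up $h^{m,m}-1$ points.
\qed

\section{Divisors with a single pair of Hodge types}\label{sec:divisors}
Let $e(Z)\in\Z[u,v]$ denote the Hodge--Deligne polynomial of a complex algebraic set $Z$.
It is additive for stratifications and multiplicative for products.
For smooth projective $Z$ it equals $\sum(-1)^{p+q}h^{p,q}(Z)u^pv^q$.
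We say that $Z$ is of Tate type if $e(Z)\in\Z[uv]$.

Recall from \cite[Theorem 7.31]{Vo} that the blow-up $\tilde X$ of $X$ along a smooth center $Z$ of codimension $c$ satisfies
\begin{equation}\label{eq:blowup}
h^{p,q}(\tilde X)=h^{p,q}(X)+\sum_{i=1}^{c-1}h^{p-i,q-i}(Z)\ .
\end{equation}
Centers of Tate type thus leave all $h^{p,q}$ with $p\neq q$ unchanged.

\begin{proposition}\label{prop:divisor}
Let $a>b\geq 0$, $s:=a+b$ and $g\geq 1$.
There is a sequence of blow-ups $W\to\CP^{s+1}$ along smooth centers of Tate type, and a smooth irreducible divisor $T\subseteq W$, such that $h^{a,b}(T)=h^{b,a}(T)=g$ and $h^{p,q}(T)=0$ for all other $p\neq q$.
\end{proposition}

The variety $T$ is birational to Schreieder's quotient $C_g^{a+b}/G^1(a,b,g)$.
If $2g+1$ is a power of three, a model with these Hodge numbers, but without the embedding, is constructed in \cite[Section 8]{Sch}, following Cynk--Hulek \cite{CH}.

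\begin{proof}
Put $\ell:=2g+1$, and let $\varepsilon_i:=1$ for $i\leq a$ and $\varepsilon_i:=-1$ for $a<i\leq s$.
On $Q:=(\CP^1)^s\times\CP^1$, with coordinates $(x_1,\ldots,x_s,t)$, consider the rational function
\[
f:=t^{-\ell}\cdot\prod_{i=1}^s\bigl(x_i(1-x_i)\bigr)^{\varepsilon_i}\ .
\]
Let $\Delta$ be the support of its divisor, and put $T^\circ:=\{f=1\}\subseteq Q\setminus\Delta$.

\textbf{The open part.}
Let $M:=\CP^1\setminus\{0,1,\infty\}$, and let $C^\circ\to M$ be the \'etale $\mu_\ell$-cover $t^\ell=x(1-x)$.
Its smooth compactification $C$ is the hyperelliptic curve $(2x-1)^2=1-4t^\ell$ of genus $g$.
A basis of $H^{1,0}(C)$ is given by $t^{j-1}dt/(2x-1)$ for $1\leq j\leq g$.
As $\ell$ is odd, the cover is totally ramified over $0$, $1$ and $\infty$.
Hence each nontrivial character of $\mu_\ell$ occurs exactly once in $H_c^\ast(C^\circ)$, in degree one.
Its eigenline has type $(1,0)$ for $g$ of these characters, and type $(0,1)$ for their inverses.

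The variety $T^\circ$ is the quotient of $(C^\circ)^s$ by the kernel of the map $\mu_\ell^s\to\mu_\ell$, $(\zeta_i)\mapsto\prod\zeta_i^{\varepsilon_i}$.
It is therefore irreducible, and the K\"unneth formula gives
\begin{equation}\label{eq:open}
e(T^\circ)=(uv-2)^s+(-1)^s\cdot g\cdot(u^av^b+u^bv^a)\ .
\end{equation}

\textbf{The ambient space.}
We stratify $(\CP^1)^s$ by the products $S=\prod S_i$, where each $S_i$ is $M$ or one of the points $0,1,\infty$.
Suppose that $c$ of the factors are points.
At these points we use the coordinates $z_i=x_i$, $1-x_i$ or $1/x_i$ respectively.
They identify a Zariski neighbourhood $Q_S$ of $S\times\CP^1$ in $Q$ with the open subset of $S\times\A^c\times\CP^1$ where all $z_i\neq 1$.
Here $\Delta$ corresponds to the toric boundary of $\A^c\times\CP^1$.

Call a morphism $W\to Q$ locally toric if over each $Q_S$ it is the pullback of a proper birational toric morphism $X_S\to\A^c\times\CP^1$ with $X_S$ smooth.
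In this case the preimage $\Delta_W$ of $\Delta$ is a simple normal crossing divisor.
Moreover, $W$ is the disjoint union of the pieces $S\times O$, where $O$ is a torus orbit of $X_S$ above $0\in\A^c$.
The intersection of two components of $\Delta_W$ is a union of such pieces, so it is of Tate type.
Blowing it up gives again a locally toric morphism.

We begin with the permutohedral variety, which is obtained from $\CP^{s+1}$ by blowing up the strict transforms of all coordinate subspaces in order of increasing dimension.
These centers are smooth and toric.
The fan of this variety refines the fan of coordinate orthants, so it has a toric morphism to $Q$.
This morphism is locally toric: over $\{x_i\neq 0,\infty\}$ it splits off the factor $\C^\ast$ with coordinate $x_i$.

Next we make $f$ a morphism.
Among all pairs of intersecting components of $\Delta_W$ along which $f$ has orders $\alpha>0>-\beta$, choose one with maximal $\alpha+\beta$ and blow up its intersection.
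This separates the pair, and $f$ has order $\alpha-\beta$ along the exceptional divisor.
If $\alpha>\beta$ and the exceptional divisor meets a pole of order $\gamma$, then this pole met the zero of order $\alpha$ before.
Hence $\alpha-\beta+\gamma<\alpha+\gamma\leq\alpha+\beta$.
The case $\alpha<\beta$ is symmetric, and for $\alpha=\beta$ there is no new pair.
So the number of pairs with the given maximal sum drops, and the process terminates.
We arrive at a locally toric $W\to Q$ on which $f:W\to\CP^1$ is a morphism.
Put $T:=f^{-1}(1)$.

\textbf{The boundary of $T$.}
The part of $T$ above the open stratum $M^s$ is $T^\circ$, and $f$ is submersive along it.
Consider a piece $S\times O$ with $c\geq 1$.
On $Q_S$ we have
\[
f=w\cdot\lambda\ ,\qquad\lambda=t^{-\ell}\prod z_i^{m_i}\ ,\qquad m_i\in\{\pm1,\pm2\}\ ,
\]
where $w$ is a unit which does not depend on $t$.
Since $\ell$ is odd, the character $\lambda$ is primitive.
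As $f$ is a morphism, either it is constantly $0$ or $\infty$ on $S\times O$, or $\lambda$ descends to a primitive character of the torus $O$.
In the second case, $f=w|_S\cdot\lambda$ is submersive on $S\times O$, and
\[
T\cap(S\times O)\cong S\times(\C^\ast)^{\dim O-1}\ .
\]
Thus $T$ is a smooth divisor, and $T\setminus T^\circ$ is of Tate type and of dimension $<s$.
It follows that $T$ is irreducible, and (\ref{eq:open}) gives its Hodge numbers with $p\neq q$.
\end{proof}

As in \cite{PS}, we now blow up inside the exceptional divisor above a point.

\begin{corollary}\label{cor:add}
Let $p>q\geq 1$, and let $X$ be a smooth projective variety of dimension $k=p+q$.
There is a sequence of smooth blow-ups of $X$ which raises $h^{p,q}$ and $h^{q,p}$ by one and leaves all other $h^{i,j}$ with $i\neq j$ unchanged.
It raises each $h^{i,i}$ by an amount which does not depend on $X$.
\end{corollary}

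\begin{proof}
Take $T\subseteq W\to\CP^{k-1}$ from Proposition \ref{prop:divisor}, with $(a,b)=(p-1,q-1)$ and $g=1$.
Blow up a point of $X$, with exceptional divisor $\CP^{k-1}$.
Then blow up the centers of $W\to\CP^{k-1}$ successively in the ambient $k$-fold.
The strict transform of the exceptional divisor is $W$, so the resulting $k$-fold contains $T$ in codimension two.
Finally, blow up $T$ and apply (\ref{eq:blowup}).
\end{proof}

\section{Proofs of Theorems \ref{thm:odd} and \ref{thm:even}}\label{sec:proofodd}
Let $(h^{p,q})_{p+q=k}$ be a symmetric collection of natural numbers.
If $h^{k,0}=0$, put $X_0:=\CP^k$.
Otherwise, let $X_0$ be the variety $T$ from Proposition \ref{prop:divisor} with $(a,b)=(k,0)$ and $g=h^{k,0}$.
For each $0<q<k/2$, we apply Corollary \ref{cor:add} exactly $h^{k-q,q}$ times with $p=k-q$.
The resulting $k$-fold $X$ has the prescribed numbers $h^{p,q}$ for $p\neq q$ and $p+q=k$, and all its other Hodge numbers with $p\neq q$ vanish.
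This proves Theorem \ref{thm:odd}.

If $k=2m$, then Corollary \ref{cor:add} also gives a constant $c(k)$ with
\[
h^{m,m}(X)\leq h^{m,m}(X_0)+c(k)\cdot\sum_{0<q<m}h^{k-q,q}\ .
\]
Here $X_0$ depends only on $k$ and $h^{k,0}$.
Blowing up points realizes every larger value of $h^{m,m}$, which proves the first case of Theorem \ref{thm:even}.

In the second case we round each $h^{p,q}$ with $p\neq q$ down to an even number.
By \cite[Corollary 13]{Sch}, every symmetric collection of even numbers with $h^{k,0}=0$ is realized in dimension $k$, once its middle entry exceeds a bound which depends only on $k$.
We realize the rounded collection with a fixed middle entry and then apply Corollary \ref{cor:add} at most $m-1$ times to correct the parities.
The resulting $h^{m,m}$ is bounded in terms of $k$.
We enlarge $C(k,0)$ accordingly and conclude by blowing up points.
\qed

\begin{proof}[Proof of Corollary \ref{cor:odd}]
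The condition is clearly necessary.
For $n\geq k$, take $X\times\CP^{n-k}$ with $X$ from Theorem \ref{thm:odd}, and note that $X$ has no odd cohomology outside degree $k$.
For $2n<k$, the collection is zero and we take $\CP^n$.
In the remaining case, $k':=2n-k$ is odd and $1\leq k'<n$.
By the first case, there is an $n$-fold $X'$ with $h^{p,q}(X')=h^{n-p,n-q}$ for $p+q=k'$.
By Serre duality, $X'$ realizes the given collection.
\end{proof}

\end{document}
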